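\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bSig}{\overline{\mathbb{GT}}_\infty}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The unitary dual of $p$-adic $\GL_\infty$}
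\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible unitary representations of $\GL_\infty(F)$ which are admissible in the sense of Olshanski, for any non-Archimedean local field $F$ with ring of integers $\cO$, and prove that all admissible factor representations are of type I. There are two series. The first consists of unramified twists of Howe duals of irreducible representations of $\GL_r(\cO)$. The second is indexed by irreducible representations of automorphism groups of finite $\cO$-modules. This gives a $p$-adic counterpart to work of Olshanski and Nessonov, and goes beyond Neretin's classification for $\GL_\infty(\Z_p)$.

The proof attaches to a representation an infinite random matrix over $F$, hence an ergodic invariant measure, and determines which such measures occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

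\subsection{Infinite-dimensional $p$-adic groups.}

Let $F$ be a non-Archimedean local field with ring of integers $\cO$, uniformizer $\varpi$, valuation $\val$ and residue field of order $q$. We assume nothing about the characteristic of $F$ or the parity of $q$. Let
\[
G=\bigcup_{n\ge1}\GL_n(F),\qquad K=\bigcup_{n\ge1}\GL_n(\cO),
\]
viewed as groups of infinite matrices which differ from the identity in finitely many entries. Let $K(n)\subset K$ consist of the block matrices $\diag(1_n,*)$.

\begin{defi}
By a \emph{representation} of $G$ we mean a unitary representation $\pi$ on a separable Hilbert space $H$ which is strongly continuous on each $\GL_n(F)$. Write $H_n$ for the space of $K(n)$-fixed vectors. We call $\pi$ \emph{admissible} if $\bigcup_n H_n$ is dense in $H$.
\end{defi}

Over the real and complex numbers this notion is due to Olshanski, who built large families of irreducible admissible representations of infinite-dimensional classical groups using Howe duality \cite{Ols90}. Nessonov classified the spherical representations of $\GL_\infty(\C)$ \cite{Nes86}, and later the admissible ones \cite{Nes01}.

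The $p$-adic theory is far less complete. The Weil representation was studied in \cite{Naz95}, and semigroups of double cosets in \cite{Ner15}. Two classification theorems come closest to our subject. Neretin \cite{Ner21} described the irreducible admissible representations of $\GL_\infty(\Z_p)$ for $p\ne2$, a result related to Tsankov's theorem on oligomorphic groups \cite{Tsa12}. Bufetov and Qiu \cite{BQ17} classified the ergodic $K\times K$-invariant measures on infinite matrices over $F$, which amounts to finding the spherical representations of a motion group. We know of no earlier classification for the group $G$ itself, even in the spherical case. This paper gives one.

\subsection{The unitary dual.}

We first describe the two series of representations.

For $r\ge0$ let $\cX_r$ be the space of $\infty\times r$ matrices over $F$ in which all but finitely many rows lie in $\cO^r$. It is a locally compact abelian group. We normalize its Haar measure so that the indicator function $\Omega$ of $\Mat_{\infty\times r}(\cO)$ has norm $1$. The groups $G$ and $\GL_r(\cO)$ have commuting unitary actions on $L^2(\cX_r)$,
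\[
(\omega_r(g)\Phi)(\xi)=|\det g|^{-r/2}\Phi(g^{-1}\xi),\qquad (\rho(k)\Phi)(\xi)=\Phi(\xi k).
\]
For an irreducible representation $\tau$ of $\GL_r(\cO)$ and $\zeta\in\C$ with $|\zeta|=1$, set
\[
\Theta_r(\tau):=\Hom_{\GL_r(\cO)}(\tau,L^2(\cX_r)),\qquad \chi_\zeta(g):=\zeta^{\val\det g}.
\]

Next let $V=\bigoplus_{i\ge1}Fe_i$ and $\Lambda=\bigoplus_{i\ge1}\cO e_i$. A \emph{lattice} is a $G$-translate of $\Lambda$. For lattices $A\subset B$, let $\St(A,B)\subset G$ be the stabilizer of the pair. It acts on the finite $\cO$-module $B/A$, and we denote the kernel of this action by $U(A,B)$. Any two surjections from $\cO^n$ onto a finite module differ by an element of $\GL_n(\cO)$. Hence $\St(A,B)/U(A,B)=\Aut(B/A)$, and $G$ is transitive on the pairs for which $B/A$ is isomorphic to a given module $M$. For an irreducible representation $\sigma$ of the finite group $\Aut(M)$, set
\[
D(M,\sigma):=\Ind_{\St(A,B)}^{G}\sigma ,
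\]
realized on square-summable sections over this countable set of pairs.

\begin{thm}\label{thm:main}
The following representations of $G$ are admissible, irreducible and pairwise inequivalent:
\begin{enumerate}
\item $\chi_\zeta\otimes\Theta_r(\tau)$, where $|\zeta|=1$, $r\in\Z_{\ge0}$, and $\tau$ runs over the irreducible representations of $\GL_r(\cO)$;
\item $D(M,\sigma)$, where $M$ runs over the isomorphism classes of finite $\cO$-modules and $\sigma$ over the irreducible representations of $\Aut(M)$.
\end{enumerate}
Every admissible factor representation of $G$ is a multiple of one of them. In particular it is of type I, and the list contains every irreducible admissible representation.
\end{thm}

A \emph{spherical function} is the matrix coefficient of a $K$-fixed unit vector in an irreducible representation.

\begin{cor}\label{cor:spherical}
The spherical functions of $(G,K)$ are the indicator function of $K$ and the functions
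\[
g\longmapsto \zeta^{\sum_i\lambda_i}\,q^{-\frac r2\sum_i|\lambda_i|}\qquad\text{for }g\in K\diag(\varpi^{\lambda_1},\varpi^{\lambda_2},\ldots)K,
\]
where $|\zeta|=1$ and $r\in\Z_{\ge0}$.
\end{cor}

Over $\C$ the spherical functions depend on arbitrarily many continuous parameters, while here there is only $\zeta$. Functions of this form appear in finite dimensions in \cite{Ner03}, so the content of Corollary \ref{cor:spherical} is that there are no others. The corollary could presumably also be reached by a limit from Tadi\'c's classification for $\GL_n(F)$ \cite{Tad86}. We do not use that classification.

\subsection{From representations to the Hall-Littlewood boundary.}

The ergodic measures we use also appear in the picture developed by Van Peski \cite{VP}, in which an invariant infinite matrix over $F$ is studied through its corners. Put $t=1/q$. The singular numbers of the strips with $s=1,2,\ldots$ columns form a coherent system on a branching graph, whose links on signatures with finite parts are
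\[
L^{s+1}_s(\nu,\lambda)=P_{\nu/\lambda}(t^s;t)\frac{P_\lambda(1,\ldots,t^{s-1};t)}{P_\nu(1,\ldots,t^s;t)}.
\]
Here $P_\lambda$ are the Hall-Littlewood polynomials \cite{Mac}. The boundary is found in \cite{VP} from explicit formulas for principally specialized skew polynomials. It is the set $\bSig$ of sequences $\mu_1\ge\mu_2\ge\cdots$ in $\Z\cup\{-\infty\}$, and the point $\mu$ corresponds to the ergodic measure $E_\mu$ of \cite{BQ17}.

A representation of $G$ produces such a matrix, namely the spectral variable of a block unipotent subgroup. Thus it has a boundary point, and the next result says which points arise. Fix an additive character $\psi$ of $F$ which is trivial on $\cO$ but not on $\varpi^{-1}\cO$.

\begin{thm}\label{thm:rank}
Let $\pi$ be an admissible factor representation of $G$. There is a unique $r\in\Z_{\ge0}\cup\{\infty\}$ such that the following holds for the point $\mu=(0,\ldots,0,-\infty,-\infty,\ldots)$ with $r$ zeros. For every $n$, every unit vector $v\in H_n$, all disjoint infinite sets $I,J\subset\{n+1,n+2,\ldots\}$, and every finitely supported $I\times J$ matrix $Y$,
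\[
\langle\pi(1+Y)v,v\rangle=\int_{\Mat_{J\times I}(F)}\psi(\tr YX)\,E_\mu(dX).
\]
\end{thm}

We call $r$ the \emph{rank} of $\pi$. The first series of Theorem \ref{thm:main} consists of the representations of finite rank, and the second of those of infinite rank.

\subsection{Proof methods and related ideas.}

To prove Theorem \ref{thm:rank} we compare one entry of the random matrix with a strip of $s$ columns. The entry computes a certain matrix coefficient exactly, in terms of the number of zero parts of $\mu$. The strip bounds the same coefficient whenever $\mu$ has $s$ finite parts. The two are compatible only if all finite parts vanish. In finite rank, the vanishing of minors of size $r+1$ then expresses every transvection through a Heisenberg group. In infinite rank, the fixed spaces of the groups $U(A,B)$ satisfy orthogonality relations which force $\pi$ to be induced.

Several ingredients have well-known antecedents. Central operators obtained by shifting a group element to infinity are a standard device of Olshanski \cite{Ols90}. Rank, and its analysis by Heisenberg groups, go back in finite dimensions to Howe, Li and Scaramuzzi \cite{How82,Li89,Sca90}. Inducing from an extremal open subgroup with fixed vectors is the method of \cite{Ols82,Tsa12,Ner21}. The only classification theorem we quote is Theorem \ref{thm:BQ} below.

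\subsection{Outline.}

Section \ref{sec:prelim} collects facts on invariant measures and spectral measures, and Section \ref{sec:boundary} proves Theorem \ref{thm:rank}. Sections \ref{sec:finite} and \ref{sec:infinite} treat finite and infinite rank. Section \ref{sec:dual} deduces Theorem \ref{thm:main} and Corollary \ref{cor:spherical}.

\section{Infinite $p$-adic matrices and spectral measures}\label{sec:prelim}

In this section we fix notation and record what we need about the measures $E_\mu$. For $S\subset\N=\{1,2,\ldots\}$ we write $V_S,\Lambda_S,G_S,K_S$ for the objects supported on the coordinates in $S$, so that $K(n)=K_{>n}$. The matrix units are $e_{ij}$, and $d_j(u)$ is the diagonal matrix with $u$ in position $j$ and $1$ elsewhere. We write $a^+=\max(a,0)$ and $(t;t)_r=\prod_{i=1}^r(1-t^i)$. The latter is the additive Haar measure of $\GL_r(\cO)$ in $\Mat_{r\times r}(\cO)$.

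\subsection{Invariant measures.}

For $\mu\in\bSig$ let $\mu_\infty=\lim_\ell\mu_\ell$, and let $E_\mu$ be the law of the infinite matrix
\begin{equation}\label{eq:Emu}
X_{ji}=\sum_{\ell:\ \mu_\ell>\mu_\infty}\varpi^{-\mu_\ell}x^{(\ell)}_jy^{(\ell)}_i+\varpi^{-\mu_\infty}Z_{ji}.
\end{equation}
Here all $x^{(\ell)}_j,y^{(\ell)}_i,Z_{ji}$ are independent and Haar distributed on $\cO$, and $\varpi^\infty=0$.

\begin{thm}[{\cite[Theorem 1.3]{BQ17}; see also \cite[Theorem 1.2 and Proposition 5.5]{VP}}]\label{thm:BQ}
The ergodic $K\times K$-invariant probability measures on $\Mat_{\infty\times\infty}(F)$ are exactly the $E_\mu$, $\mu\in\bSig$. Hence, by ergodic decomposition, every invariant probability measure has the form $\int E_\mu\,P(d\mu)$ for a Borel probability measure $P$ on $\bSig$.
\end{thm}

\begin{lem}\label{lem:levels}
Let $X$ have law $E_\mu$.
\begin{enumerate}
\item The entries $X_{11},X_{22}$ are independent and identically distributed, and for $k\in\Z$,
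\[
\mathbb{E}\,\psi(\varpi^{-k}X_{11})=g_k(\mu):=q^{-\sum_\ell(k+\mu_\ell)^+}.
\]
The numbers $g_k(\mu)$, $k\in\Z$, determine $\mu$.
\item Suppose $\mu_s>-\infty$. Let $X_j=(X_{j1},\ldots,X_{js})$, and let $\cL$ be the $\cO$-module generated by $X_2,X_3,\ldots$. Then $X_1\in\cL$ almost surely, and $\Pr(X_1\in\varpi\cL)=q^{-s}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first claim is visible in \eqref{eq:Emu}. For independent Haar variables $x,y\in\cO$ we have $\mathbb{E}\psi(\varpi^{-m}xy)=\Pr(x\in\varpi^m\cO)=q^{-m^+}$. The last term of \eqref{eq:Emu} contributes the indicator of $k+\mu_\infty\le0$. If $\mu_\infty$ is finite, this is the contribution to $g_k(\mu)$ of the infinitely many parts equal to $\mu_\infty$. Finally, whenever $g_k(\mu)\ne0$ we have $g_{k+1}(\mu)/g_k(\mu)=q^{-\#\{\ell:\mu_\ell\ge-k\}}$, and these counts determine $\mu$.

(2) Condition on the $y^{(\ell)}_i$. The rows $X_j$ become independent and Haar distributed on the compact module $\cL_0\subset F^s$ generated by $\varpi^{-\mu_\infty}\cO^s$ and the vectors $\varpi^{-\mu_\ell}(y_1^{(\ell)},\ldots,y_s^{(\ell)})$ with $\mu_\ell>\mu_\infty$. This module has rank $s$ almost surely. Indeed, either $\mu_\infty$ is finite, or the vectors with $\ell\le s$ are all present and almost surely linearly independent. The rows $X_2,X_3,\ldots$ almost surely span $\cL_0/\varpi\cL_0$, so $\cL=\cL_0$ by Nakayama's lemma. Both claims follow.
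\end{proof}

\begin{rmk}
The two parts of the lemma concern levels $1$ and $s$ of the Hall-Littlewood graph. If $\mu$ has integer parts, the singular numbers of $\cL$ have the law $M^\mu_s$ of \cite[Theorem 1.1]{VP}. For $s=1$ the product formula there reads $M_1^\mu(\lambda)=(1-t^{\mu'_\lambda})\prod_{x>\lambda}t^{\mu'_x}$ with $\mu'_x=\#\{\ell:\mu_\ell\ge x\}$, and its sum over $\lambda\le-k$ telescopes to $g_k(\mu)$. We gave a direct proof so as to allow parts equal to $-\infty$.
\end{rmk}

\subsection{The spectral matrix.}

Let $\pi$ be a representation of $G$ and let $I,J\subset\N$ be disjoint. The matrices $1+Y$, with $Y$ a finitely supported $I\times J$ matrix, form an abelian subgroup $N_{I,J}$. By the spectral theorem and Kolmogorov extension, there is a unique projection-valued measure on $\Mat_{J\times I}(F)$ such that
\[
\pi(1+Y)=\psi(\tr YX).
\]
Here and below, $\Phi(X)$ denotes the integral of a bounded Borel function $\Phi$ against this measure, and $\one(\cdots)$ denotes a spectral projection. We write $X=X_{J,I}$ when the index sets matter. These measures are compatible with shrinking $I$ and $J$, and all operators $\Phi(X)$ lie in the von Neumann algebra $\pi(G)''$.

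The \emph{law of $X$ in a unit vector $v$} is the probability measure $\|\one(X\in\cdot)v\|^2$. Conjugating $N_{I,J}$ shows that
\begin{equation}\label{eq:cov}
\pi(gh)\,\Phi(X)\,\pi(gh)^{-1}=\Phi(h^{-1}Xg)\qquad\text{for }g\in G_I,\ h\in G_J .
\end{equation}

\section{The boundary point of a representation}\label{sec:boundary}

In this section $\pi$ is an admissible factor representation. We prove Theorem \ref{thm:rank}, and then extend its bound on the rank of $X$ to all coordinates and all vectors.

\begin{lem}\label{lem:phi}
There is a function $\phi:G\to\C$ such that
\begin{equation}\label{eq:phi}
\langle\pi(g)v,w\rangle=\phi(g)\langle v,w\rangle\qquad\text{for all }n\ge0,\ v,w\in H_n,\ g\in G_{>n}.
\end{equation}
It is $K$-bi-invariant and satisfies $\phi(g^{-1})=\overline{\phi(g)}$. If $g\in G_S$ and $h\in G_T$ with $S\cap T=\emptyset$, then $\phi(gh)=\phi(g)\phi(h)$.
\end{lem}

\begin{proof}
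Let $g^{[N]}=\diag(1_N,g)$. The group $K(n)$ contains the finitary permutations of $\{n+1,n+2,\ldots\}$. So for $v,w\in H_n$, the number $\langle\pi(g^{[N]})v,w\rangle$ is independent of $N\ge n$, and it equals $\langle\pi(g)v,w\rangle$ if $g\in G_{>n}$. By admissibility, $\pi(g^{[N]})$ converges weakly. The limit lies in $\pi(G)''$. It commutes with $\pi(G)$ because $g^{[N]}$ commutes with $\GL_N(F)$, so it is a scalar $\phi(g)$.

This gives \eqref{eq:phi} and the first two properties. For the last, take a unit vector $v\in H_n$. After conjugating by a permutation we may assume $g,h\in G_{>n}$. For large $N$, the element $gh$ is conjugate to $gh^{[N]}$ by a permutation in $K(n)$. Therefore
\[
\phi(gh)=\lim_{N\to\infty}\langle\pi(g)\pi(h^{[N]})v,v\rangle=\phi(g)\phi(h).\qedhere
\]
\end{proof}

Put $f(k)=\phi(d_1(\varpi^k))$ for $k\in\Z$. By the lemma,
\begin{equation}\label{eq:f}
\pi(d_j(u))\to f(\val u)\quad\text{weakly as }j\to\infty,
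\end{equation}
and $\phi(g)=\prod_if(\lambda_i)$ for $g\in K\diag(\varpi^{\lambda_1},\varpi^{\lambda_2},\ldots)K$.

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $v,I,J$ be as in the statement, and consider the law of $X=X_{J,I}$ in $v$. Its Fourier transform is $Y\mapsto\phi(1+Y)$. So, after $I$ and $J$ are identified with $\N$, it does not depend on $n,v,I,J$. By \eqref{eq:cov} it is $K_J\times K_I$-invariant, and by Theorem \ref{thm:BQ} it equals $\int E_\mu\,P(d\mu)$ for some $P$.

Take distinct $i,i'\in I$ and distinct $j,j'\in J$. Lemmas \ref{lem:levels}(1) and \ref{lem:phi} give
\[
\int g_k^2\,dP=\phi(1+\varpi^{-k}e_{ij}+\varpi^{-k}e_{i'j'})=\phi(1+\varpi^{-k}e_{ij})^2=\Big(\int g_k\,dP\Big)^2 .
\]
Thus every $g_k$ is $P$-almost surely constant, and $P$ is concentrated at a single point $\mu$.

For $k\ge0$, the Smith normal form of $\left(\begin{smallmatrix}1&\varpi^{-k}\\0&1\end{smallmatrix}\right)$ is $\diag(\varpi^{-k},\varpi^k)$. Hence
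\begin{equation}\label{eq:fg}
|f(k)|^2=g_k(\mu)\qquad(k\ge0).
\end{equation}
The case $k=0$ shows that $\mu_1\le0$. The case $k=1$ then shows that
\begin{equation}\label{eq:f1}
|f(1)|^2=q^{-r},\qquad r:=\#\{\ell:\mu_\ell=0\}.
\end{equation}

It remains to show that $\mu_s>-\infty$ implies $s\le r$. Keep only $s$ columns of $X$. Fix $j\in J$, let $X_j$ be the corresponding row, and let $\cL$ be the module generated by the other rows. By Lemma \ref{lem:levels}(2),
\[
\one(X_j\in\cL)v=v,\qquad\|\one(X_j\in\varpi\cL)v\|^2=q^{-s}.
\]
For $d=d_j(\varpi)$, formula \eqref{eq:cov} gives $\pi(d)\one(X_j\in\cL)=\one(X_j\in\varpi\cL)\pi(d)$. Therefore
\[
|f(1)|=|\langle\pi(d)v,v\rangle|=|\langle\pi(d)v,\one(X_j\in\varpi\cL)v\rangle|\le q^{-s/2}.
\]
Comparing with \eqref{eq:f1} gives $s\le r$.
\end{proof}

For finite $r$, the measure $E_\mu$ in Theorem \ref{thm:rank} is the law of the product of independent Haar matrices over $\cO$ of sizes $\infty\times r$ and $r\times\infty$.

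\begin{lem}\label{lem:minors}
Suppose $\pi$ has rank $r<\infty$. If $I,J\subset\N$ are disjoint and $|I|=|J|=r+1$, then $\one(\det X_{J,I}\ne0)=0$.
\end{lem}

\begin{proof}
It suffices to show that this projection kills each unit vector $v\in H_n$ with $n\ge\max(I\cup J)$. Choose disjoint sets $I',J'\subset\{n+1,n+2,\ldots\}$ of size $r+1$, and let $\tilde X=X_{J\cup J',I\cup I'}$. Let $\mathcal B$ be the set of matrices of this shape which have rank greater than $r$ and vanishing $J'\times I'$ minor.

If a matrix $Z$ has rank greater than $r$, the $J'\times I'$ minor of $k_1Zk_2$ is a nonzero polynomial in $(k_1,k_2)$. So for every $Z$, the set of $(k_1,k_2)\in K_{J\cup J'}\times K_{I\cup I'}$ with $k_1Zk_2\in\mathcal B$ is Haar null. By \eqref{eq:cov} and Fubini's theorem,
\[
\int_{K_{J\cup J'}\times K_{I\cup I'}}\|\one(\tilde X\in\mathcal B)\pi(k)v\|^2\,dk=0 .
\]
The integrand is continuous, so it vanishes at $k=1$. By Theorem \ref{thm:rank}, the $J'\times I'$ minor vanishes almost surely in $v$. Hence $\tilde X$ has rank at most $r$ almost surely in $v$.
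\end{proof}

\section{Representations of finite rank}\label{sec:finite}

In this section $r<\infty$ is fixed. We first decompose $\omega_r$, and then show that every factor representation of rank $r$ contains a twist of one of its constituents. The case $r=0$ is included, with $\cX_0$ a point.

\subsection{Weyl systems.}

Let $a$ and $b$ range over the finitely supported matrices over $F$ of sizes $r\times\infty$ and $\infty\times r$. By their \emph{indices} we mean the column indices of $a$ and the row indices of $b$. A \emph{Weyl system} is a pair of unitary representations $a\mapsto Q(a)$ and $b\mapsto T(b)$ on one Hilbert space, continuous on finite-dimensional subspaces, such that
\begin{equation}\label{eq:weyl}
T(b)Q(a)T(b)^{-1}=\psi(-\tr ab)\,Q(a).
\end{equation}
Write $Q(a)=\psi(\tr a\xi)$ and $T(b)=\psi(\tr b\eta)$ for the spectral decompositions. Thus $\xi$ has rows $\xi_j\in F^r$ and $\eta$ has columns $\eta_i\in F^r$. For $i\ne j$, the variables $\xi_j$ and $\eta_i$ have a joint spectral measure.

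The \emph{standard} system acts on $L^2(\cX_r)$ by $(Q(a)\Phi)(\xi)=\psi(\tr a\xi)\Phi(\xi)$ and $(T(b)\Phi)(\xi)=\Phi(\xi-b)$. It is related to $\omega_r$ by
\begin{equation}\label{eq:norm}
\omega_r(g)Q(a)\omega_r(g)^{-1}=Q(ag^{-1}),\qquad\omega_r(g)T(b)\omega_r(g)^{-1}=T(gb),
\end{equation}
\begin{equation}\label{eq:transv}
\omega_r(1+ce_{ij})=\psi(c\,\xi_j\eta_i)\qquad(i\ne j,\ c\in F).
\end{equation}
The last identity holds because $1+ce_{ij}$ translates row $i$ by $c\xi_j$.

Let $\Omega_{>m}$ be the indicator that all rows beyond $m$ are integral. The spaces $L^2(\Mat_{m\times r}(F))\otimes\Omega_{>m}$ are fixed by $K(m)$ and have dense union, so $\omega_r$ is admissible. Computing on these spaces gives
\begin{equation}\label{eq:fomega}
\omega_r(d_j(u))\to q^{-r|\val u|/2}\quad\text{weakly as }j\to\infty .
\end{equation}

We need the following form of the Stone--von Neumann theorem.

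\begin{lem}\label{lem:svn}
Given a Weyl system, let $H'_m$ be the space of vectors fixed by $Q(a)$ and $T(b)$ for all integral $a,b$ supported on indices greater than $m$. Let $H'$ be the closure of $\bigcup_mH'_m$. Then $H'$ is invariant, and as a Weyl system it is isomorphic to $L^2(\cX_r)\otimes H'_0$. The standard system is irreducible.
\end{lem}

\begin{proof}
Let $\Gamma$ be the additive group of pairs $\gamma=(a,b)$, let $\Gamma_\cO$ be the subgroup of integral pairs, and put $W(\gamma)=Q(a)T(b)$. On $\Gamma_\cO$, the map $W$ is a representation. By \eqref{eq:weyl}, $W(\gamma)H_0'$ is the joint eigenspace of $\Gamma_\cO$ for the character given by the commutator with $\gamma$. Distinct classes in $\Gamma/\Gamma_\cO$ give distinct characters.

The integral pairs supported on indices at most $m$ form a compact group acting on $H'_m$. Each of its characters comes from some $\gamma$ supported on those indices. Hence
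\[
H'=\bigoplus_{\gamma\in\Gamma/\Gamma_\cO}W(\gamma)H'_0,
\]
and the action of $W$ on this sum is determined by \eqref{eq:weyl}. For the standard system, $H'=L^2(\cX_r)$ and $H'_0=\C\Omega$. Comparing the two decompositions gives the isomorphism. An operator commuting with the standard system preserves the cyclic line $\C\Omega$, so it is a scalar.
\end{proof}

\subsection{Howe duality.}

\begin{prop}\label{prop:howe}
We have $\omega_r(G)''=\rho(\GL_r(\cO))'$. Consequently $\omega_r=\bigoplus_\tau\Theta_r(\tau)\otimes\tau$, and the $\Theta_r(\tau)$ are nonzero, irreducible and pairwise inequivalent.
\end{prop}

\begin{proof}
The inclusion $\subset$ is clear. By Lemma \ref{lem:svn}, the operators $Q(a)T(b)$ span a $\sigma$-weakly dense subspace of the bounded operators. Averaging over $\GL_r(\cO)$ is a $\sigma$-weakly continuous projection onto $\rho(\GL_r(\cO))'$. So it suffices to show that $\omega_r(G)''$ contains each operator
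\[
\bar W:=\int_{\GL_r(\cO)}\rho(k)^{-1}Q(a)T(b)\rho(k)\,dk=\int_{\GL_r(\cO)}Q(k^{-1}a)T(bk)\,dk .
\]

Let $a,b$ be supported on $S=\{1,\ldots,m\}$, and let $I,J$ be disjoint $r$-element sets beyond $m$. By \eqref{eq:transv},
\[
z:=X_{J,I}=\xi_J\eta_I,\qquad y:=X_{S,I}=\xi_S\eta_I .
\]
Regard $a$ as a $J\times S$ matrix and $b$ as an $S\times J$ matrix. The operator
\[
R=\one(z\in\GL_r(\cO))\,\psi(\tr ayz^{-1})\,\omega_r(1+b)
\]
lies in $\omega_r(G)''$. It commutes with $\xi_J$ and $\eta_I$. For given values of these with $z\in\GL_r(\cO)$, it acts on the first $m$ rows as $Q(\xi_J^{-1}a)T(b\xi_J)$.

Take $\Phi,\Psi\in L^2(\Mat_{m'\times r}(F))\otimes\Omega_{>m'}$ with $m\le m'<\min(I\cup J)$. In the factor $\Omega_{>m'}$, the variables $\xi_J$ and $\eta_I$ are independent Haar matrices over $\cO$. Their product lies in $\GL_r(\cO)$ exactly when both do. Hence
\[
\langle R\Phi,\Psi\rangle=(t;t)_r^2\,\langle\bar W\Phi,\Psi\rangle .
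\]
As $I$ and $J$ move to infinity, $R$ therefore converges weakly to $(t;t)_r^2\bar W$. This proves the equality of algebras.

The remaining claims follow once every $\tau$ is known to occur in $\rho$. This holds because $L^2(\GL_r(\cO))\otimes\Omega_{>r}\subset L^2(\cX_r)$ is a copy of the regular representation.
\end{proof}

\subsection{Exhaustion.}

\begin{prop}\label{prop:finite}
An admissible factor representation $\pi$ of rank $r<\infty$ contains $\chi_\zeta\otimes\Theta_r(\tau)$ for some $\zeta$ and $\tau$.
\end{prop}

\begin{proof}
Fix a unit vector $v\in H_n$. Let $I=\{n+1,\ldots,n+r\}$, $J=\{n+r+1,\ldots,n+2r\}$ and $S=\N\setminus(I\cup J)$. We identify $S$ with $\N$ by the increasing bijection, which gives an isomorphism $\iota:G\to G_S$. We also identify $J$ with $\{1,\ldots,r\}$.

\emph{Step 1: a Weyl system.} Put $z=X_{J,I}$, $y=X_{S,I}$ and $\tilde H=\one(z\in\GL_r(\cO))H$. The groups $G_S$, $N_{S,J}$ and $N_{I,S}$ commute with $N_{I,J}$, so they preserve $\tilde H$. On $\tilde H$ define
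\[
\xi=yz^{-1},\qquad\eta=X_{J,S},\qquad Q(a)=\psi(\tr a\xi),\qquad T(b)=\psi(\tr b\eta)=\pi(1+b),
\]
where $b$ is regarded as an $S\times J$ matrix.

Apply \eqref{eq:cov} to the block $X_{S\cup J,I}$. Conjugation by $\pi(1+b)$ replaces $(z,y)$ by $(z,y-bz)$, and hence $\xi$ by $\xi-b$. So \eqref{eq:weyl} holds. In the same way, \eqref{eq:norm} holds with $\pi\circ\iota$ in place of $\omega_r$. For distinct $i,j\in S$, Lemma \ref{lem:minors} says that
\[
X_{J\cup\{j\},I\cup\{i\}}=\begin{pmatrix}z&\eta_i\\y_j&X_{ji}\end{pmatrix}
\]
is singular. On $\tilde H$ this means that $X_{ji}=y_jz^{-1}\eta_i=\xi_j\eta_i$. Thus \eqref{eq:transv} also holds with $\pi\circ\iota$ in place of $\omega_r$.

\emph{Step 2: $v$ is not orthogonal to $H'$.} Let $H'\subset\tilde H$ be the space of Lemma \ref{lem:svn}, and let $v'=\one(z\in\GL_r(\cO))v$. By Theorem \ref{thm:rank}, $\langle v,v'\rangle=(t;t)_r^2>0$. Since $K(n)$ fixes $v$, the variables $y_j$ and $\eta_i$ with $i,j>n$ are almost surely integral in $v$. They commute with $z$, so they are also integral in $v'$, where $z^{-1}$ is integral too. Hence $v'\in H'_n\subset H'$.

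\emph{Step 3: the action on $H'$.} By \eqref{eq:norm}, $H'$ is $G_S$-invariant. Identify it with $L^2(\cX_r)\otimes H'_0$. For $g\in G$, the operators $\pi(\iota g)$ and $\omega_r(g)\otimes1$ conjugate the Weyl system in the same way. Since the standard system is irreducible,
\[
\pi(\iota g)|_{H'}=\omega_r(g)\otimes\chi(g)
\]
for a unitary representation $\chi$ of $G$ on $H'_0$. By \eqref{eq:transv}, $\chi$ is trivial on the matrices $1+ce_{ij}$. These generate the kernel of the determinant, so $\chi(g)=\chi_0(\det g)$.

Now take $g=d_j(u)$ and let $j\to\infty$. By \eqref{eq:f} and \eqref{eq:fomega},
\[
f(\val u)=q^{-r|\val u|/2}\chi_0(u).
\]
So $\chi_0(u)$ is a scalar depending only on $\val u$. That is, $\chi$ is a multiple of $\chi_\zeta$ for some $\zeta$.

\emph{Step 4: return to $G$.} For each $g\in G$, the element $\iota g$ is conjugate to $g$ by a permutation in $K(n)$. Hence $\langle\pi(\iota g)v,v\rangle=\langle\pi(g)v,v\rangle$, and the cyclic representations generated by $v$ under $\pi$ and under $\pi\circ\iota$ are equivalent. Composing this equivalence with the projection onto $H'$ gives, by Steps 2 and 3, a nonzero intertwiner from a subrepresentation of $\pi$ to a multiple of $\chi_\zeta\otimes\omega_r$. By Proposition \ref{prop:howe}, there is then a nonzero intertwiner to some irreducible $\chi_\zeta\otimes\Theta_r(\tau)$. Its adjoint embeds that representation in $\pi$.
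\end{proof}

\section{Representations of infinite rank}\label{sec:infinite}

In this section we study the vectors fixed by the groups $U(A,B)$. We use them first to show that factor representations of infinite rank are induced, and then to distinguish the induced representations.

\subsection{Fixed vectors.}

A lattice $L$ has \emph{level $n$} if $L=L_0\oplus\Lambda_{>n}$, where $L_0\subset V_{\le n}$ is a compact open submodule. Every lattice has level $n$ for all large $n$. Fix $n$. For lattices $A,B$ of level $n$, define
\[
U^-(B)=\{1+Y\in N_{>n,\le n}:YB_0\subset\Lambda_{>n}\},\qquad U^+(A)=\{1+Y\in N_{\le n,>n}:Y\Lambda_{>n}\subset A_0\}.
\]

\begin{lem}\label{lem:gen}
If $A\subset B$ have level $n$, then $U(A,B)$ is generated by $K(n)$, $U^-(B)$ and $U^+(A)$.
\end{lem}

\begin{proof}
These three groups lie in $U(A,B)$. Let $U'$ be the subgroup they generate. After conjugating by $\GL_n(F)$ we may assume $B=\Lambda$. Take $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in U(A,B)\cap\GL_m(F)$, with $a$ of size $n\times n$. Then $g\in\GL_m(\cO)$, and the columns of $a-1$ and $b$ lie in $A_0$.

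Modulo $\varpi$, the map $b$ is injective on $\ker d$. Choose an integral matrix $Y$ such that, modulo $\varpi$, its image is a complement to the image of $d$ and $Yb$ is injective on $\ker d$. Then $d+Yb$ is invertible over $\cO$. After multiplying $g$ on the left by an element of $U^-(B)$, we may therefore assume that $d$ is invertible over $\cO$. Then
\[
g=\begin{pmatrix}1&bd^{-1}\\0&1\end{pmatrix}\begin{pmatrix}a_1&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\d^{-1}c&1\end{pmatrix},\qquad a_1=a-bd^{-1}c .
\]
The outer factors lie in $U'$. We have $a_1\in\GL_n(\cO)$, and the columns of $\alpha=a_1-1$ lie in $A_0$. The identity
\[
\begin{pmatrix}a_1&0\\0&a_1^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\-a_1^{-1}&1\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-\alpha a_1^{-1}\\0&1\end{pmatrix}
\]
in $\GL_{2n}(\cO)$ shows that its left side lies in $U'$. Multiplying by an element of $K(n)$, we find that the middle factor of $g$ lies in $U'$ as well.
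\end{proof}

Let $\pi$ be an admissible representation. Denote by $P^-(B)$ and $P^+(A)$ the orthogonal projections onto the vectors fixed by $U^-(B)$ and $U^+(A)$. Since $K(n)$ normalizes both groups, these projections preserve $H_n$.

\begin{lem}\label{lem:proj}
Let $A,A',B,B'$ have level $n$. The following statements hold on $H_n$.
\begin{enumerate}
\item $P^-(B)P^-(B')=P^-(B\cap B')$ and $P^+(A)P^+(A')=P^+(A+A')$.
\item If $A\subset B$, then $P^-(B)$ and $P^+(A)$ commute, and their product is the projection onto $H^{U(A,B)}$.
\item If $A_0=\varpi^\nu\cO^n$ and $B_0=\varpi^{-\nu}\cO^n$, then $P^-(B)P^+(A)\to1$ strongly as $\nu\to\infty$.
\item If $\pi$ is a factor representation of infinite rank and $A\not\subset B$, then $P^-(B)P^+(A)=P^+(A)P^-(B)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The groups $U^-(B)$ and $U^-(B')$ commute and generate $U^-(B\cap B')$, because the dual of $B_0\cap B_0'$ is the sum of the duals. Likewise $U^+(A)$ and $U^+(A')$ commute and generate $U^+(A+A')$.

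(2) Write $P^-=P^-(B)$ and $P^+=P^+(A)$. For $S\subset\{n+1,n+2,\ldots\}$, let $U^\pm_S$ be the subgroups supported on $\{1,\ldots,n\}\cup S$, and let $P^\pm_S$ be the corresponding projections. Let $v\in H_n$. For finite $S$, the norm $\|P^\pm_Sv\|$ depends only on $|S|$, by invariance under permutations. Taking limits, we get $\|P_S^\pm v\|=\|P^\pm v\|$ for every infinite $S$. Since $P^\pm\le P^\pm_S$, it follows that $P^\pm_Sv=P^\pm v$.

Now take disjoint infinite sets $S,T$. For $1+Y\in U^-_S$ and $1+Y'\in U^+_T$,
\begin{equation}\label{eq:comm}
(1+Y)(1+Y')=(1+Y')(1+Y)(1+YY').
\end{equation}
As $A_0\subset B_0$, the last factor lies in $C=N_{S,T}\cap K$. The group $C$ commutes with $U_S^-$ and $U_T^+$, and it is contained in $K(n)$. So $U^-_S$ and $U^+_T$ act on $H^C\supset H_n$, and their actions commute. Hence for $v\in H_n$,
\[
P^-P^+v=P^-_SP^+_Tv=P^+_TP^-_Sv=P^+P^-v .
\]
Lemma \ref{lem:gen} identifies the range of the product.

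(3) Let $v\in H_n$ and $1+Y\in U^-(B)$. The entries of $Y$ lie in $\varpi^\nu\cO$. By row reduction, $1+Y$ is conjugate under $K(n)$ to an element of $U^-(B)\cap\GL_{2n}(F)$. Continuity on $\GL_{2n}(F)$ gives $\sup_Y\|\pi(1+Y)v-v\|\to0$ as $\nu\to\infty$. The vector $P^-(B)v$ lies in the closed convex hull of the orbit of $v$, so $P^-(B)v\to v$. The same argument applies to $P^+(A)$.

(4) Choose $u\in A_0$ and a linear form $\theta$ on $V_{\le n}$ with $\theta(B_0)\subset\cO$ and $\theta(u)=\varpi^{-1}$. Let $e_j^*$ denote the coordinate forms. For distinct $i,j>n$ put
\[
x_i=1+e_i\otimes\theta\in U^-(B),\qquad y_j=1+u\otimes e_j^*\in U^+(A).
\]
As in \eqref{eq:comm}, $x_iy_j=y_jx_i(1+\varpi^{-1}e_{ij})$. So if $v\in H_n$ is fixed by $U^+(A)$, then
\[
\langle\pi(x_i)v,v\rangle=\langle\pi(1+\varpi^{-1}e_{ij})v,\pi(x_i)^{-1}v\rangle\qquad\text{for all }j>n,\ j\ne i .
\]
In infinite rank, $E_\mu$ is the Haar measure on integral matrices. By Theorem \ref{thm:rank}, the vectors $\pi(1+\varpi^{-1}e_{ij})v$ for different $j$ are therefore orthogonal, and so they tend weakly to $0$. Thus $\langle\pi(x_i)v,v\rangle=0$.

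For $i'\ne i$, the element $x_{i'}^{-1}x_i$ is conjugate to $x_i$ under $K(n)$. Hence the vectors $\pi(x_i)v$ are orthogonal too. If $w$ is fixed by $U^-(B)$, then $\langle v,w\rangle=\langle\pi(x_i)v,w\rangle\to0$ as $i\to\infty$. So the two projections have orthogonal ranges in $H_n$.
\end{proof}

\subsection{Exhaustion.}

\begin{prop}\label{prop:infinite}
An admissible factor representation $\pi$ of infinite rank contains $D(M,\sigma)$ for some $M$ and $\sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:proj}(2) and (3), some $U(A,B)$ has a nonzero fixed vector. Choose such a pair with $|B/A|$ minimal. Let $(A',B')\ne(A,B)$ be a $G$-translate of it. We claim that $H^{U(A,B)}\perp H^{U(A',B')}$.

Take $n$ so that all four lattices have level $n$, and let $v\in H^{U(A,B)}$. Since $|B'/A'|=|B/A|$, either $B\not\subset B'$ or $A'\not\subset A$. In the first case, Lemma \ref{lem:proj}(1) gives
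\[
P^-(B')v=P^-(B\cap B')P^+(A)v .
\]
If $A\subset B\cap B'$, this vector is fixed by $U(A,B\cap B')$ by Lemma \ref{lem:proj}(2), so it vanishes by minimality. Otherwise it vanishes by Lemma \ref{lem:proj}(4). In the second case, $P^+(A')v=P^+(A+A')P^-(B)v$ vanishes for the same two reasons. Both $P^-(B')$ and $P^+(A')$ fix $H^{U(A',B')}$ pointwise, so the claim follows.

The spaces $\pi(g)H^{U(A,B)}$, $g\in G/\St(A,B)$, are thus mutually orthogonal. Their sum is the representation induced from the action of $\St(A,B)$ on $H^{U(A,B)}$. This action factors through the finite group $\Aut(B/A)$, so it contains an irreducible representation $\sigma$.
\end{proof}

\subsection{Irreducibility.}

\begin{prop}\label{prop:irred}
The representations $D(M,\sigma)$ are admissible, irreducible, pairwise inequivalent and of infinite rank.
\end{prop}

\begin{proof}
Each $U(A,B)$ contains some $K(n)$ and meets every $\GL_m(F)$ in an open subgroup. This gives continuity and admissibility.

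We claim that a lattice $L$ with finite $U(A,B)$-orbit satisfies $A\subset L\subset B$. Let all three have level $n$. Suppose $L\not\subset B$. Choose a linear form $\theta$ on $V_{\le n}$ which is integral on $B_0$ but not on $L_0$. The lattices $(1+e_i\otimes\theta)L$, $i>n$, lie in the orbit. They are distinct, because $i$ is the only coordinate beyond $n$ which takes non-integral values on the $i$th lattice. Suppose instead that $A\not\subset L$, and choose $u\in A_0\setminus L_0$. The lattices $(1+u\otimes e_j^*)L$, $j>n$, lie in the orbit. They are distinct, because $e_j$ is the only basis vector beyond $n$ missing from the $j$th lattice. This proves the claim.

Let $B/A\cong M$. A $U(A,B)$-fixed vector in $D(M',\sigma')$ is square-summable, so it is supported on pairs $(A',B')$ with finite orbit. By the claim, these satisfy $A\subset A'\subset B'\subset B$.

An intertwiner $D(M,\sigma)\to D(M',\sigma')$ is determined by its restriction to the fibre over $(A,B)$, which it maps to $U(A,B)$-fixed vectors. If the intertwiner is nonzero, this forces $|M'|\le|M|$. Applying the same argument to its adjoint gives $|M'|=|M|$. The only possible pair $(A',B')$ is then $(A,B)$. So $M'\cong M$, and the restriction is an $\Aut(M)$-map $\sigma\to\sigma'$. Schur's lemma now gives irreducibility and inequivalence.

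Finally, $d_j(\varpi)$ moves the pair $(A,B)$ for all large $j$. Hence $f(1)=0$, and the rank is infinite by \eqref{eq:f1}.
\end{proof}

\section{The unitary dual}\label{sec:dual}

We now assemble the results of the previous two sections.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The representations $\chi_\zeta\otimes\Theta_r(\tau)$ are admissible because $\omega_r$ is and $\chi_\zeta$ is trivial on $K$. They are irreducible by Proposition \ref{prop:howe}. By \eqref{eq:fomega}, they have
\begin{equation}\label{eq:ffinal}
f(k)=\zeta^kq^{-r|k|/2}.
\end{equation}
The invariant $f(1)$ therefore determines $r$ and $\zeta$, and Proposition \ref{prop:howe} then separates the different $\tau$. Proposition \ref{prop:irred} treats the second series. The two series are disjoint because $f(1)=0$ exactly on the second.

By Theorem \ref{thm:rank}, an admissible factor representation has a rank. By Proposition \ref{prop:finite} or \ref{prop:infinite}, it contains one of the listed irreducible representations. A factor representation which contains an irreducible representation is a multiple of it.
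\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spherical}]
Let $\pi$ be irreducible with a $K$-fixed unit vector $v$. Then $\pi(\GL_n(F))v\subset H_n$, so $\pi$ is admissible. By \eqref{eq:phi} with $n=0$, the spherical function is $\phi(g)=\prod_if(\lambda_i)$. In finite rank, $f$ is given by \eqref{eq:ffinal}. In infinite rank, $f(k)=0$ for $k\ne0$ by \eqref{eq:fg}, so $\phi$ is the indicator of $K$.

Conversely, $\Omega$ gives a $K$-fixed vector in $\chi_\zeta\otimes\Theta_r(\tau)$ for trivial $\tau$. The delta function at $\Lambda$ is a $K$-fixed vector in the representation $\ell^2(G/K)$, which is the case $M=0$ of the second series.
\end{proof}

\begin{rmk}
The subgroups $U(A,B)$ form a neighbourhood basis of the identity for a group topology on $G$. By Lemma \ref{lem:proj}(2) and (3), the admissible representations are exactly the unitary representations which are continuous in this topology. So Theorem \ref{thm:main} describes the whole unitary dual of this topological group.
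\end{rmk}

\begin{rmk}
We have treated only the general linear group. For symplectic, orthogonal and unitary groups, the spectral matrix is symmetric, alternating or Hermitian. The classification of invariant measures on symmetric matrices in \cite{BQ17} would be the natural starting point in the symplectic case. We make no claim about these groups here.
\end{rmk}

\begin{thebibliography}{Ner21}

\bibitem[BQ17]{BQ17} A. I. Bufetov and Y. Qiu, \emph{Ergodic measures on spaces of infinite matrices over non-Archimedean locally compact fields}, Compos. Math. 153 (2017).

\bibitem[How82]{How82} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in Harmonic Analysis and Group Representations, Liguori, Naples, 1982.

\bibitem[Li89]{Li89} J.-S. Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. 71 (1989).

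\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Naz95]{Naz95} M. Nazarov, \emph{The oscillator semigroup over a non-Archimedean field}, J. Funct. Anal. 128 (1995).

\bibitem[Ner03]{Ner03} Yu. A. Neretin, \emph{The beta function of the Bruhat--Tits building and deformation of $l^2$ on the set of $p$-adic lattices}, Sb. Math. 194 (2003).

\bibitem[Ner15]{Ner15} Yu. A. Neretin, \emph{Infinite-dimensional $p$-adic groups, semigroups of double cosets, and inner functions on Bruhat--Tits buildings}, Izv. Math. 79 (2015).

\bibitem[Ner21]{Ner21} Yu. A. Neretin, \emph{Description of unitary representations of the group of infinite $p$-adic integer matrices}, Represent. Theory 25 (2021).

\bibitem[Nes86]{Nes86} N. I. Nessonov, \emph{A complete classification of the representations of $\GL(\infty)$ containing the identity representation of the unitary subgroup}, Mat. Sb. 130 (1986).

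\bibitem[Nes01]{Nes01} N. I. Nessonov, \emph{A complete classification of the admissible representations of infinite-dimensional classical matrix groups, I, II}, Mat. Fiz. Anal. Geom. 8 (2001) and 9 (2002).

\bibitem[Ols82]{Ols82} G. I. Olshanski, \emph{New ``large'' groups of type one}, J. Soviet Math. 18 (1982).

\bibitem[Ols90]{Ols90} G. I. Olshanski, \emph{Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe}, in Representation of Lie Groups and Related Topics, Gordon and Breach, 1990.

\bibitem[Sca90]{Sca90} R. Scaramuzzi, \emph{A notion of rank for unitary representations of general linear groups}, Trans. Amer. Math. Soc. 319 (1990).

\bibitem[Tad86]{Tad86} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Tsa12]{Tsa12} T. Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. 22 (2012).

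\bibitem[VP]{VP} R. Van Peski, \emph{Hall-Littlewood polynomials, boundaries, and $p$-adic random matrices}, Int. Math. Res. Not. (2023).

\end{thebibliography}

\end{document}
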